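\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,bbm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbbm{1}}
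\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Boundary terms for Braverman--Kazhdan spaces]{Boundary terms for Braverman--Kazhdan spaces\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Poisson summation formula over number fields on the affine closure of $P^{\der}\backslash G$. Here $P$ is any parabolic subgroup of a split classical group, or one of a large class of parabolic subgroups, including the Borel subgroup, of a split exceptional group. The formula holds for all Schwartz functions. Each side is a sum, over all rational points of the closure, of terms that are local at every finite place. On the basic affine space the terms are local at every place, and their sum is the only functional, up to scalars, that is invariant under the rational modulation group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
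\tableofcontents

\section{Introduction}

Let $E$ be a number field with adele ring $\A_E$, and fix a nontrivial character $\psi$ of $E\backslash\A_E$. Let $G$ be a split, semisimple, simply connected group over $E$. Fix a Levi subgroup $M$, and write $\cP(M)$ for the set of parabolic subgroups with Levi factor $M$. For $P\in\cP(M)$ let $X_P$ be the affine closure of $X_P^\circ:=P^{\der}\backslash G$. It is the disjoint union of the orbits $X_Q^\circ$ for $Q\supseteq P$, and the smallest orbit is a point $0$. Following Braverman and Kazhdan \cite{BK99,BK02}, one has Schwartz spaces and Fourier transforms
\[
\cF_{P|P'}:\cS(X_P(\A_E))\longrightarrow \cS(X_{P'}(\A_E)),\qquad P,P'\in\cP(M).
\]
The functional $f\mapsto\sum_{x\in X_P^\circ(E)}f(x)$ is not invariant under these transforms. The Poisson summation conjecture predicts that it becomes invariant once \textbf{boundary terms} are added. As in the conjecture for reductive monoids \cite{BK00}, these terms should be supported on the rational points of $X_P-X_P^\circ$. They cannot be values of $f$, because $f$ is usually unbounded there.

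A summation formula under local assumptions that remove the boundary terms is given in \cite{BK02}. For arbitrary test functions, previous results concern maximal $P$. In that case the boundary terms are residues of degenerate Eisenstein series \cite{GL,CG}, and Hsu \cite{Hsu:asymp} proved such a formula when $G$ is classical or $G_2$. This description does not show that the residues are attached to the point $0$. For even-dimensional quadrics much more is known. The residues are expressed through germs at the origin by Gurevich and Kazhdan \cite{GK} over function fields, and by Hsu \cite{Hsu:geom}, building on Getz \cite{Getz}, over number fields. These works use the fact that the Schwartz space of a quadric is a minimal representation, which is special to that case. In \cite{Hsu:geom} it is suggested that the boundary terms of other Braverman--Kazhdan spaces, such as the Lagrangian Grassmannian, can also be made geometric. In this paper we attach a boundary term to each rational point of the boundary, for all classical groups and for parabolic subgroups of any corank.

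We need one definition. If $P,P'\in\cP(M)$ are adjacent and generate $Q$, then the fibers of $X_P^\circ\to X_Q^\circ$ are copies of the space $Y_\beta^\circ$ attached to a maximal parabolic subgroup of an almost simple group $G_\beta$ (see \S\ref{ssec:geom}). We say that $M$ is of \textbf{classical type} if every $G_\beta$ is of type $A$, $B$, $C$ or $D$. We say that it is of \textbf{linear type} if every $Y_\beta$ is a vector space. The following are of classical type:
\begin{itemize}
\item every Levi subgroup of a classical group;
\item every nonmaximal Levi subgroup of $G_2$, $F_4$ or $E_6$;
\item every Levi subgroup of $E_7$ or $E_8$ of semisimple rank at most $4$.
\end{itemize}
A maximal torus, for which $X_P^\circ$ is the basic affine space, is of linear type for every $G$. Our main theorem is as follows.

\begin{thm}\label{thm:main}
Suppose $M$ is of classical type. There is a unique family of linear functionals $\ev_x$ on $\cS(X_P(\A_E))$, indexed by $P\in\cP(M)$ and $x\in X_P(E)$, with the following properties.
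\begin{enumerate}
\item If $x\in X_P^\circ(E)$, then $\ev_x(f)=f(x)$.
\item If $v$ is a finite place and $\phi$ is a locally constant function on $X_P(E_v)$, then
\[
\ev_x(\phi f)=\phi(x)\,\ev_x(f).
\]
\item For all $f\in\cS(X_P(\A_E))$ and $P'\in\cP(M)$,
\[
\sum_{x\in X_P(E)}\ev_x(f)=\sum_{x\in X_{P'}(E)}\ev_x\big(\cF_{P|P'}f\big),
\]
and both sums converge absolutely.
\end{enumerate}
\end{thm}

Property (ii) says that $\ev_x(f)$ sees only the germ of $f$ at $x$ at each finite place. When $P$ is maximal, uniqueness identifies $\ev_0$ with the residues in \cite{Hsu:asymp}. For the split even quadrics it is therefore the quantity computed in \cite{Hsu:geom}.

The functionals are given by a formula that involves no analytic continuation. Let $\fa:=X_*(M^{\ab})\otimes\RR$, which acts on Schwartz functions by normalized dilations $\tau(t)$ at infinity. In \S\ref{sec:proof} we write down a constant coefficient differential operator $\Box$ on $\fa$, together with a fundamental solution $\cK_R$ of it for each parabolic subgroup $R\supseteq M$. They depend only on the root system. Then
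\begin{equation}\label{eq:ev0}
\ev_0(f)=\sum_{\substack{R\supseteq M\\ \la P,R\ra=G}}(-1)^{r(R)}\int_{\fa}\cK_R(t)\sum_{y\in X_P^\circ(E)}\tau(t)\Box f(y)\,dt,
\end{equation}
where $\la P,R\ra$ is the subgroup generated by $P$ and $R$, and $r(R)$ is the rank of $R$ relative to $M$. For $x\in X_Q^\circ(E)$, the term $\ev_x(f)$ is given by the same formula for the Levi subgroup of $Q$, applied to the restriction of $f$ to the fiber over $x$.

In linear type we obtain more. Let $X_P\subset V_P$ be the Pl\"ucker embedding, and let $\Theta(f)$ denote the left side of Theorem \ref{thm:main}(iii). Let $\Gamma$ be the group of automorphisms of $\cS(X_P(\A_E))$ generated by $G(E)$ and the operators
\[
\cF_{P'|P}\circ\psi(\ell(\cdot))\circ\cF_{P|P'},\qquad P'\in\cP(M),\quad \ell\in V_{P'}^\vee(E).
\]
This is a version of the rational modulation group of \cite{Mod}.

\begin{thm}\label{thm:linear}
Suppose $M$ is of linear type, for instance a maximal torus.
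\begin{enumerate}
\item The identity $\ev_x(\phi f)=\phi(x)\ev_x(f)$ also holds when $v$ is archimedean and $\phi$ is a tempered function on $V_P(E_v)$.
\item The space of continuous $\Gamma$-invariant functionals on $\cS(X_P(\A_E))$ is spanned by $\Theta$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thm:main} has two parts. First, for maximal $P$, we show that the residues in \cite{Hsu:asymp} vanish when $f$ vanishes near $0$ at one finite place. We do this by comparing exponents of Jacquet modules with exponents of constant terms. Second, we glue the resulting rank one formulae by an alternating sum over all $R\supseteq M$. Locality of the glued formula comes down to the vanishing of the Euler characteristic of a half-open interval. Removing boundary terms by a differential operator is an idea that goes back at least to \cite{KR}. In rank one the alternating sum has three terms, and a similar combination appears in Lafforgue's nonlinear Poisson formula \cite{Laf}.

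\begin{rem}
Outside linear type we use the rank one results of \cite{Hsu:asymp,Hsu:Weyl} and Franke's filtration \cite{Franke}. In types $B$, $C$ and $D$ we also use Arthur's classification \cite{Arthur}, whose remaining inputs are supplied by \cite{AGIKMS,HD}. Two things are not proved here. We do not treat the cases where some $G_\beta$ is exceptional, and we prove locality at the archimedean places only in linear type.
\end{rem}

In \S\ref{sec:prelim} we fix notation and recall the local theory in rank one. Schwartz spaces in higher rank are studied in \S\ref{sec:nonarch} and \S\ref{sec:arch}. The global rank one statement is proved in \S\ref{sec:rankone}. We prove Theorem \ref{thm:main} in \S\ref{sec:proof} and Theorem \ref{thm:linear} in \S\ref{sec:linear}.

\section{Preliminaries}\label{sec:prelim}

From now on $M$ is of classical type. We fix a split maximal torus in $M$ and a Chevalley basis, which give integral structures and measures on unipotent groups.

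\subsection{Parabolic subgroups and fibers}\label{ssec:geom}

The nonzero images of coroots in $\fa$ define a hyperplane arrangement in $\fa^*$. Its faces $C_R$ are indexed by the parabolic subgroups $R\supseteq M$, and its chambers by $\cP(M)$. Let $r(R)$ be the codimension of $C_R$.

Let $\Psi$ be the set of images of coroots that are primitive in $X_*(M^{\ab})$. Each hyperplane comes from exactly one pair $\pm\beta\in\Psi$. Let $\Psi_P$ be the set of $\beta\in\Psi$ that are positive on $C_P$, and $\Psi^R$ the set of those that vanish on $C_R$. For $Q\supseteq P$,
\begin{equation}\label{eq:contain}
R\subseteq Q\quad\Longleftrightarrow\quad \text{every }\beta\in\Psi_P-\Psi^Q\text{ is positive on }C_R .
\end{equation}
The walls of $C_P$ give a basis $(\beta_i)_{i\in I_P}$ of $X_*(M^{\ab})$, whose members we call simple for $P$. The dual basis $(\omega_i)$ consists of fundamental weights. For $Q\supseteq P$ put $I_Q:=\{i:\beta_i\notin\Psi^Q\}$.

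The Pl\"ucker embedding $x\mapsto(x_i)$ realizes $X_P$ as a closed subvariety of a product $V_P=\prod_{i\in I_P}V_i$ of fundamental representations. We have $(m^{-1}x)_i=\omega_i(m)x_i$ for $m\in M^{\ab}$. The orbit $X_Q^\circ$ is the locus where $x_i\ne0$ exactly for $i\in I_Q$. Let $\pi_Q$ be the map that sets the other coordinates to zero.

Let $G_Q$ be the derived group of the Levi subgroup of $Q$ containing $M$, and let $Y_Q$ be the Braverman--Kazhdan space of $(G_Q,P\cap G_Q)$. Then $Y_Q^\circ=P^{\der}\backslash Q^{\der}\subseteq X_P^\circ$. The map $\pi_Q:X_P^\circ\to X_Q^\circ$ is a Zariski locally trivial fibration, and its fiber over the image $x$ of $g\in G$ is $Y_Q^\circ g$. The map $y\mapsto yg$ extends to an affine linear map of Pl\"ucker spaces that sends $0$ to $x$. For a function $f$ on $X_P^\circ$ we write
\[
f^Q_g(y):=f(yg),\qquad y\in Y_Q^\circ .
\]
For $(G_Q,M\cap G_Q)$ the roles of $\Psi$ and $\fa$ are played by $\Psi^Q$ and its span $\fa^Q$. Both classical type and linear type are inherited by this pair.

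If $\Psi^Q=\{\pm\beta\}$ with $\beta\in\Psi_P$, then exactly one simple factor $G_\beta$ of $G_Q$ is not contained in $M$. In this case $Y_Q$ depends only on $\beta$, and we denote it by $Y_\beta$.

\subsection{Fourier transforms}

Let $F$ be a completion of $E$. If $F$ is nonarchimedean, let $\OO$, $\varpi$ and $q$ be its ring of integers, a uniformizer and the residue cardinality. We give $V_i(F)$ a norm that is invariant under the standard maximal compact subgroup $K$ of $G(F)$ and satisfies $|x_i|=1$ on the image of $K$. The torus $M^{\ab}(F)$ acts unitarily on $L^2(X_P^\circ(F))$ by
\[
\tau(m)f(x):=\delta_P^{1/2}(m)f(m^{-1}x).
\]

Consider first $Y=Y_\beta$ and $Y'=Y_{-\beta}$. The Mellin transform
\[
f_\chi:=\int_{F^\times}\chi(u)\,\tau(\beta(u))f\,d^\times u
\]
of a function on $Y^\circ(F)$ is a section of the normalized degenerate principal series $I(\chi)$ of $G_\beta(F)$. Decomposing the dual nilradical under a principal $\mathfrak{sl}_2$ of the dual Levi subgroup gives pairs $(s_j,k_j)\in\frac12\mathbb Z_{\ge0}\times\mathbb Z_{>0}$ for $1\le j\le n$. They are the same for $Y$ and $Y'$. Since $G_\beta$ is classical we have $k_j\le2$, and every $k_j$ is $1$ if the fundamental weight defining $Y$ is minuscule. Put
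\[
a(\chi):=\prod_jL(1+s_j,\chi^{k_j}).
\]
The unitary operator $\cF_Y:L^2(Y^\circ(F))\to L^2(Y'^\circ(F))$ acts on Mellin transforms as
\begin{equation}\label{eq:normalized}
\prod_j\gamma(-s_j,\chi^{k_j},\psi)\cdot\mathcal R_\chi ,
\end{equation}
where $\mathcal R_\chi$ is the standard intertwining operator. Its inverse is $\cF_{Y'}$ \cite{BK02,GHL}.

For adjacent $P,P'$, the operator $\cF_{P|P'}$ is $\cF_{Y_\beta}$ applied in each fiber. In general one composes along a minimal gallery. On Mellin transforms the composite is the standard intertwining operator times one scalar for each separating hyperplane, so it does not depend on the gallery. It follows that $\cF_{P'|P''}\cF_{P|P'}=\cF_{P|P''}$ for all $P,P',P''$. These operators commute with $G(F)$ and with $\tau$. If $P,P'\subseteq Q$, then $\cF_{P|P'}$ acts in each fiber of $\pi_Q$ as the corresponding transform for $G_Q$.

\subsection{The local theory in rank one}

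Let $\cS(Y(F))$ be the Schwartz space of \cite{GHL}. For archimedean $F$ and a smooth $F$-variety $U$, let $\cD(U)$ be the ring of algebraic differential operators on $\mathrm{Res}_{F/\RR}U$ with complex coefficients.

\begin{thm}[{\cite{GHL}, \cite[Theorems 1.2, 1.5 and \S8]{Hsu:asymp}, \cite{Hsu:Weyl}}]\label{thm:local}
Let $Y=Y_\beta$. Then $\cF_Y$ is an isomorphism from $\cS(Y(F))$ to $\cS(Y'(F))$.
\begin{enumerate}
\item If $F$ is nonarchimedean, then $\cS(Y(F))=C_c^\infty(Y^\circ(F))+\cF_{Y'}C_c^\infty(Y'^\circ(F))$. For $f$ in this space, $f_{\chi|\cdot|^s}/a(\chi|\cdot|^s)$ is a Laurent polynomial in $q^{-s}$. If $\psi$ is unramified, $\cF_Y$ takes the spherical function with $f_\chi(1)=a(\chi)$ for unramified $\chi$ to the corresponding function on $Y'$.
\item If $F$ is archimedean, then $\cS(Y(F))$ is the Fr\'echet space of all $f$ with $Df\in L^2$ for every $D\in\cD(Y^\circ)$. Moreover $\cF_Y\cD(Y^\circ)\cF_Y^{-1}=\cD(Y'^\circ)$.
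\end{enumerate}
\end{thm}

When $Y$ is a vector space, $\cF_Y$ is the usual Fourier transform and these statements are classical.

\section{Schwartz spaces: nonarchimedean}\label{sec:nonarch}

Let $F$ be nonarchimedean. For $Q\supseteq P$ put
\[
\cS^Q:=\sum_{P'\in\cP(M),\ P'\subseteq Q}\cF_{P'|P}\,C_c^\infty(X_{P'}^\circ(F)),\qquad \cS(X_P(F)):=\cS^G .
\]
The space $\cS(X_P(F))$ is the one defined in \cite{BK02}. For $\beta\in\Psi$, with the pairs $(s_j,k_j)$ of $Y_\beta$, set
\[
d_\beta:=\prod_j\Big(1-q^{-1-s_j}\tau(\beta(\varpi))^{-k_j}\Big),\qquad d_P^Q:=\prod_{\beta\in\Psi_P\cap\Psi^Q}d_\beta .
\]
The operator $d_\beta$ is invertible on $L^2$, with inverse a product of geometric series. In rank one it multiplies $f_\chi$ by $\prod_j(1-q^{-1-s_j}\chi(\varpi)^{k_j})$. By Theorem \ref{thm:local}(i) it therefore maps $\cS(Y_\beta(F))$ into $C_c^\infty(Y_\beta^\circ(F))$. Applying this in fibers along a minimal gallery gives
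\begin{equation}\label{eq:denominator}
\Big(\prod_{\beta\in\Psi_{P'}-\Psi_P}d_\beta\Big)\cF_{P|P'}\,C_c^\infty(X_P^\circ(F))\subseteq C_c^\infty(X_{P'}^\circ(F)).
\end{equation}
The operator $\tau(\beta(\varpi))^{-1}$ multiplies the values of $|x_i|$ on the support of a function by $q^{-\la\omega_i,\beta\ra}$. If $\beta\in\Psi_P-\Psi^Q$, then $\la\omega_i,\beta\ra\ge0$ for all $i\in I_Q$, with strict inequality for some $i$. Hence we have the following support property.
\begin{equation}\label{eq:support}
\parbox{0.86\textwidth}{If $h\in C_c^\infty(X_P^\circ(F))$ and $S\subseteq\Psi_P-\Psi^Q$, then $\prod_{\beta\in S}d_\beta^{-1}h$ has compact support in $X_P^\circ(F)$ over every compact subset of $X_Q^\circ(F)$.}
\end{equation}
The first part of the next lemma adapts an argument of \cite{BK99}.

\begin{lem}\label{lem:char}
\begin{enumerate}
\item A function $f\in L^2$ lies in $\cS^Q$ if and only if $d_{P'}^Q\cF_{P|P'}f\in C_c^\infty(X_{P'}^\circ(F))$ for all $P'\subseteq Q$.
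\item If $f\in\cS(X_P(F))$ and $\kappa\in C_c^\infty(X_Q^\circ(F))$, then $(\kappa\circ\pi_Q)f\in\cS^Q$. In particular $f_g^Q\in\cS(Y_Q(F))$ for all $g\in G(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The condition in (i) is necessary by \eqref{eq:denominator}. For the converse, view the $d_{P'}^Q$ as elements of the group algebra of the lattice $X_*(M^{\ab})$. Given a character of this lattice, there is a $P'\subseteq Q$ such that its absolute value is at most $1$ on $\Psi_{P'}\cap\Psi^Q$. So the $d_{P'}^Q$ have no common zero, and $1=\sum_{P'}c_{P'}d_{P'}^Q$ in the group algebra. Then
\[
f=\sum_{P'}\cF_{P'|P}\big(c_{P'}d^Q_{P'}\cF_{P|P'}f\big)\in\cS^Q.
\]

For (ii), let $P'\subseteq Q$. Multiplication by $\kappa\circ\pi_Q$ commutes with $d_{P'}^Q\cF_{P|P'}$. Also
\[
d_{P'}^Q\cF_{P|P'}f=\prod_{\beta\in\Psi_{P'}-\Psi^Q}d_\beta^{-1}h,
\]
where $h=d^G_{P'}\cF_{P|P'}f$ has compact support by (i). Now apply \eqref{eq:support} and (i). The last assertion holds because the transforms defining $\cS^Q$ act in the fibers of $\pi_Q$.
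\end{proof}

\begin{lem}\label{lem:module}
Let $\phi$ be locally constant on $X_P(F)$. Then $\phi\,\cS^Q\subseteq\cS^Q$ for all $Q\supseteq P$. If $\phi(0)=0$, then $\phi\,\cS^G\subseteq\sum_{Q\ne G}\cS^Q$.
\end{lem}

\begin{proof}
We use induction on $Q$, the case $Q=P$ being clear. Let $f\in\cS^Q$. Since $d_P^Qf$ has compact support, $f$ is supported in a compact subset of $X_P(F)$ on which $x_i\neq0$ for $i\in I_Q$. By Lemma \ref{lem:char}(ii) we have $(\phi\circ\pi_Q)f\in\cS^Q$.

For small $\epsilon>0$, the functions $\phi$ and $\phi\circ\pi_Q$ agree at the points of this compact set where $|x_j|\le\epsilon$ for all $j\in I_P-I_Q$. Hence
\[
(\phi-\phi\circ\pi_Q)f=\sum_{j\in I_P-I_Q}\phi_j\one_{|x_j|>\epsilon}f
\]
with each $\phi_j$ locally constant. By Lemma \ref{lem:char}(ii), $\one_{|x_j|>\epsilon}f\in\cS^{Q_j}$, where $I_{Q_j}=I_Q\cup\{j\}$. By induction the $j$th term also lies in $\cS^{Q_j}$. This proves the first claim, and the case $Q=G$ gives the second.
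\end{proof}

The basic function is $b_P:=(d_P^G)^{-1}\one_{X_P^\circ(\OO)}$. Suppose $\psi$ is unramified. Theorem \ref{thm:local}(i) gives $\cF_{P|P'}b_P=b_{P'}$ for adjacent $P,P'$, and hence for all $P,P'$. So $b_P\in\cS(X_P(F))$ by Lemma \ref{lem:char}(i). For $g\in G(\OO)$, the function $(b_P)_g^Q$ is the basic function of $Y_Q$.

Every $f\in\cS(X_P(F))$ has the form $(d_P^G)^{-1}h$ with $h\in C_c^\infty(X_P^\circ(F))$. Expanding the geometric series shows that $f$ has bounded support and that
\begin{equation}\label{eq:bound}
|f(x)|\le C_f\prod_{i\in I_P}|x_i|^{-A}
\end{equation}
for a constant $A$ depending only on the root system. For $b_P$ we may take $C_f=1$ after enlarging $A$. Indeed, $b_P=1$ on $X_P^\circ(\OO)$, we have $\prod|x_i|^{-1}\ge2$ on the rest of its support, and each geometric series has sum at most $2$.

\section{Schwartz spaces: archimedean}\label{sec:arch}

Let $F$ be archimedean. As proposed in \cite{BK02}, we define the Fr\'echet space
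\[
\cS(X_P(F)):=\{f\in C^\infty(X_P^\circ(F)):Df\in L^2\text{ for all }D\in\cD(X_P^\circ)\}.
\]
The construction of the conjugate operators in (iv) below follows \cite{BBP}, where $P$ is a Borel subgroup.

\begin{prop}\label{prop:arch}
Let $f\in\cS(X_P(F))$. All operations and constants below are continuous in $f$.
\begin{enumerate}
\item For every $N$ we have $|f(x)|\le C_{f,N}\prod_i|x_i|^{-A}(1+|x_i|)^{-N}$.
\item If $\phi$ is a tempered function on $V_P(F)$, then $\phi f\in\cS(X_P(F))$. If $\phi$ has compact support and equals $1$ near $0$, then $\phi(\cdot/m)f\to f$ as $m\to\infty$.
\item For $Q\supseteq P$, the map $g\mapsto f_g^Q$ is smooth with values in $\cS(Y_Q(F))$.
\item We have $\cF_{P|P'}f\in\cS(X_{P'}(F))$. On Schwartz functions, $\cF_{P|P'}\cD(X_P^\circ)\cF_{P|P'}^{-1}=\cD(X_{P'}^\circ)$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $\cD(X_P^\circ)$ contains the polynomials and the vector fields of $M^{\ab}\times G$. So (i) follows from the Iwasawa decomposition and the Sobolev inequality, after enlarging $A$.

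For (ii), choose real coordinates on $V_P(F)$. If $D$ has order $k$, Taylor's formula gives
\[
D(\phi f)=\sum_{|\mu|\le k}\frac{1}{\mu!}(\partial^\mu\phi)\,D_\mu f,
\]
where $D_\mu\in\cD(X_P^\circ)$ is an iterated commutator of $D$ with the coordinates. Both claims follow.

The variety $X_Q^\circ$ is covered by translates $\Omega$ of its big cell. These are principal affine open sets, and over each of them $G\to X_Q^\circ$ has a section. Thus $\pi_Q^{-1}(\Omega)\cong Y_Q^\circ\times\Omega$ is a principal open subset of $X_P^\circ$. By quasi-coherence, every element of
\[
\cD(\pi_Q^{-1}(\Omega))=\cD(Y_Q^\circ)\otimes\cD(\Omega)
\]
lies in $\cD(X_P^\circ)$ after multiplication by a unit on $\Omega$. Such an operator therefore takes $f$ to a function that is square integrable over compact subsets of $\Omega(F)$. The Sobolev inequality on $\Omega(F)$ gives $f\in C^\infty(\Omega(F),\cS(Y_Q(F)))$, which proves (iii).

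For (iv) we may assume that $P$ and $P'$ are adjacent and generate $Q$. Over $\Omega$ the transform is $\cF_{Y_\beta}\otimes1$. By Theorem \ref{thm:local}(ii), it conjugates any $D'\in\cD(X_{P'}^\circ)$ to an algebraic differential operator on $\pi_Q^{-1}(\Omega)$. These operators agree on overlaps, because they act in the same way on test functions. So they glue to some $D\in\cD(X_P^\circ)$, and $D'\cF_{P|P'}f=\cF_{P|P'}Df\in L^2$. Exchanging $P$ and $P'$ completes the proof.
\end{proof}

\section{The summation formula in rank one}\label{sec:rankone}

\subsection{Adelic Schwartz spaces}

Let
\[
\cS(X_P(\A_E)):=\widehat{\bigotimes}_{v|\infty}\cS(X_P(E_v))\otimes{\bigotimes_{v\nmid\infty}}'\cS(X_P(E_v)),
\]
using the completed projective tensor product at infinity and the basic functions at the finite places. A functional is called continuous if it is continuous in the archimedean component. By \S\ref{sec:nonarch} and \S\ref{sec:arch}, the transforms $\cF_{P|P'}$ act on these spaces, and $f_\gamma^Q\in\cS(Y_Q(\A_E))$ for $\gamma\in G(E)$. Put
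\[
\Theta^\circ(f):=\sum_{x\in X_P^\circ(E)}f(x).
\]
For $t\in\fa$, let $\tau(t)$ be the action of the element of $M^{\ab}(E\otimes\RR)$ on which each character $\omega$ takes the value $e^{\la\omega,t\ra/[E:\QQ]}$. For $\beta\in\Psi$ set
\[
\partial_\beta:=-\frac{d}{du}\tau(u\beta)\Big|_{u=0},\qquad p_\beta(z):=\prod_{j=1}^n(k_jz+1+s_j)^n .
\]
The roots of $p_\beta=p_{-\beta}$ are real and negative.

\begin{lem}\label{lem:growth}
There is a $c>0$ such that, whenever $\xi\in\fa^*$ satisfies $\la\xi,\beta\ra\ge c$ for all $\beta\in\Psi_P$,
\[
\sum_{x\in X_P^\circ(E)}|\tau(t)f(x)|\le C_{f,\xi}\,e^{-\la\xi,t\ra}\qquad\text{for all }t\in\fa .
\]
The constant is continuous in $f$.
\end{lem}

\begin{proof}
Write $t_i=\la\omega_i,t\ra$ and $d=[E:\QQ]$. In the sum, each $x_i$ runs over nonzero vectors in a lattice. Its adelic norm is bounded below by the product formula. By \eqref{eq:bound} and Proposition \ref{prop:arch}(i), for every $N$ the sum is at most a constant times
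\[
e^{\la\rho_P,t\ra}\prod_ie^{-At_i}\sum_{x_i\neq0}\big(1+e^{t_i/d}\|x_i\|\big)^{-N},
\]
where $\|\cdot\|$ is a Euclidean norm on $V_i(E\otimes\RR)$. The inner sum is $O(e^{-B_it_i})$ on all of $\RR$, for any $B_i$ with $\dim V_i<B_i<N/d$.
\end{proof}

\subsection{Locality of the residues}

\begin{prop}\label{prop:rankone}
For each $\beta\in\Psi$ there is a continuous functional $\BT_\beta$ on $\cS(Y_\beta(\A_E))$ such that
\begin{enumerate}
\item $\Theta^\circ(f)+\BT_\beta(f)=\Theta^\circ(\cF_{Y_\beta}f)+\BT_{-\beta}(\cF_{Y_\beta}f)$;
\item $\BT_\beta(p_\beta(\partial_\beta)f)=0$;
\item $\BT_\beta(f)=0$ if $f=f_v\otimes f^v$ with $v$ finite and $f_v\in C_c^\infty(Y_\beta^\circ(E_v))$.
\end{enumerate}
\end{prop}

If $Y_\beta$ is a vector space, we take $\BT_\beta(f)=f(0)$ and the proposition is the classical Poisson formula. For the rest of this section we assume that $G=G_\beta$ and that $P$ is maximal, with fundamental weight $\omega$. We write $\chi_s=\chi|\cdot|^s$, and $\Eis(f_{\chi_s})$ for the degenerate Eisenstein series of the global Mellin transform of $f$.

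By \cite[Theorem 1.6]{Hsu:asymp}, part (i) holds with $\BT_\beta(f)$ a fixed multiple of a sum of residues of $\Eis(f_{\chi_s})$. The residues are taken at idele class characters $\eta$ such that $\mathrm{Re}(\eta)<0$ and $\mathcal R_{\eta_v}$ has a nonzero kernel for every $v$.

Let $v$ be finite. The scalar in \eqref{eq:normalized} is finite and nonzero at $\eta_v$. By Theorem \ref{thm:local}(i), the inverse of \eqref{eq:normalized} is holomorphic wherever $a$ is. So $\eta_v$ is a pole of $a$, that is, $\eta_v^{k_j}=|\cdot|_v^{-1-s_j}$ for some $j$. Since this holds for all finite $v$,
\begin{equation}\label{eq:eta}
\eta=\chi_\sigma,\qquad p_\beta(\sigma)=0,\qquad \chi^2=1,\qquad\text{and }\chi=1\text{ if }\omega\text{ is minuscule}.
\end{equation}

Let $G'$ be $\mathrm{PGL}_m$, $\mathrm{Sp}_{2m}$ or the split group $\mathrm{SO}_m$, according to the type of $G$. The weight $\omega$ is a character of the Levi subgroup of $G'$ unless it is minuscule. So by \eqref{eq:eta} the character $\chi_s\circ\omega$ always makes sense on $G'$. The flag varieties of $G$ and $G'$ are the same. Therefore sections extend uniquely to $G'(\A_E)$, compatibly with Eisenstein series and intertwining operators, and we may work on $G'$.

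Fix a Borel subgroup $B$ of $G'$ and a Weyl invariant inner product on real weights. For a weight $\mu$ put
\[
\|\mu\|_+:=\max\{(\mathrm{Re}\,\mu,\zeta):\zeta\text{ dominant},\ |\zeta|\le1\}.
\]
This is the length of the dominant part of $\mathrm{Re}\,\mu$ in the sense of Langlands. Exponents of constant terms and of Jacquet modules are taken along $B$ and are normalized, so the trivial representation has exponent $-\rho$.

\begin{lem}\label{lem:exponents}
Let $\varphi$ be an automorphic form on $G'(\A_E)$ with cuspidal support on $B$. Suppose that every exponent $\mu$ of its constant term satisfies $\|\mu\|_+<c$. Let $v$ be finite, and let $\pi$ be an irreducible subquotient of the $G'(E_v)$-module generated by $\varphi$. Then every exponent $\mu$ of the Jacquet module of $\pi$ satisfies $\|\mu\|_+<c$.
\end{lem}

\begin{proof}
Franke \cite[\S6, Theorem 14]{Franke} filters the space of automorphic forms by the dominant parts of their exponents. The graded pieces are quotients of representations induced from the discrete spectrum of Levi subgroups, tensored with polynomials, at points of the closed positive chamber. We may order the filtration by $\|\cdot\|_+$. It follows that $\pi$ is a subquotient of $\mathrm{Ind}(\Pi_v\otimes e^\nu)$, where $\Pi$ is a unitary discrete automorphic representation of a standard Levi subgroup $L$ with cuspidal support on $B\cap L$, and $\nu$ is real with $|\nu|<c$.

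We claim that every exponent $\mu_L$ of $\Pi_v$ has real part a nonpositive combination of the positive roots of $L$. On a general linear factor of $L$, the representation $\Pi$ is a character \cite{MW}, and the claim is clear.

On the symplectic or orthogonal factor, $\Pi$ belongs to the packet of a parameter $\boxplus\,\sigma_i\boxtimes[d_i]$, with each $\sigma_i$ a self-dual cuspidal representation of a general linear group \cite[Theorem 1.5.2]{Arthur}. The Satake parameters of $\Pi$ come from idele class characters, so every $\sigma_i$ is a character by \cite{JS}. The local parameter at $v$ is then bounded and trivial on the Deligne $\mathrm{SL}_2$. The members of its packet are the Aubert duals of tempered representations (\cite[\S7.1]{Arthur}, \cite{AGIKMS}). Aubert duality acts on exponents through the longest Weyl element \cite{Aubert}, so the claim follows from Casselman's criterion for temperedness.

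By the geometric lemma, each exponent of $\pi$ has the form $w(\mu_L+\nu)$, where $w$ keeps the positive roots of $L$ positive. For dominant $\zeta$ with $|\zeta|\le1$ we get
\[
(\mathrm{Re}\,w(\mu_L+\nu),\zeta)\le(w\nu,\zeta)\le|\nu|<c.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:holomorphic}
Let $\eta=\chi_\sigma$ be as in \eqref{eq:eta}. Let $f$ be a pure tensor that is $K$-finite at infinity, with $f_v\in C_c^\infty(Y_\beta^\circ(E_v))$ for some finite $v$. Then $\Eis(f_{\chi_s})$ is holomorphic at $s=\sigma$.
\end{lem}

\begin{proof}
Fix $f^v$. The Mellin transforms of the possible $f_v$ generate the module of germs at $\sigma$ of holomorphic sections of $I(\chi_{v,s})$. We let the component at $v$ run over this module. Since $I(\eta_v)$ has finite length, Nakayama's lemma shows that the module is finitely generated over $G'(E_v)$ and the ring of holomorphic germs. So the order of the pole of the Eisenstein series at $\sigma$ has a maximum.

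Suppose this maximum is positive. The corresponding Laurent coefficient defines a nonzero $G'(E_v)$-equivariant map from $I(\eta_v)$ to the space of automorphic forms with cuspidal support on $B$. Let $\pi$ be an irreducible quotient of its image.

Let $\bar P$ be the standard parabolic subgroup conjugate to $P^{\op}$, with Levi subgroup $\bar M$ and fundamental weight $\bar\omega$. Put
\[
\lambda:=|\sigma|\bar\omega-\rho_{\bar M},\qquad c:=|\sigma|\,|\bar\omega| .
\]
By the functional equation, $\Eis(f_{\chi_s})$ is the Eisenstein series on $\bar P$ of the Mellin transform of $\cF_{Y_\beta}f$. That section is holomorphic at $s=\sigma$, because it is a holomorphic multiple of the global product $a(\chi_s^{-1})$, which converges for $\mathrm{Re}(s)<0$.

The constant term along $B$ is a sum over the Weyl elements $w$ that keep the positive roots of $\bar M$ positive. At $s=\sigma$ the term of $w$ has an exponent with real part $w\lambda$. The term $w=1$ is the section itself, so it does not contribute to the pole. For $w\ne1$ and a dominant unit vector $\zeta$,
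\[
(w\lambda,\zeta)\le|\sigma|(w\bar\omega,\zeta)<c,
\]
because $w\rho_{\bar M}$ is a nonnegative combination of positive roots and $w\bar\omega$ is not dominant. So $\|w\lambda\|_+<c$. By Lemma \ref{lem:exponents}, every exponent $\mu$ of $\pi$ satisfies $\|\mu\|_+<c$.

On the other hand, $\pi$ is a quotient of $I(\eta_v)$. By Bernstein's second adjointness, the Jacquet module of $\pi$ along $P^{\op}$ contains the character $\eta_v\circ\omega$. So $\pi$ has an exponent with real part $\lambda$. But $\|\lambda\|_+\ge(\lambda,\bar\omega)/|\bar\omega|=c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rankone}]
First consider the dense subspace spanned by pure tensors that are $K$-finite at infinity, and let $\BT_\beta$ be the sum of residues above. Lemma \ref{lem:holomorphic} gives (iii).

For a general $f$ in this subspace, apply that lemma to $d_\beta f$, with $d_\beta$ acting at one finite place. We find that $\Eis(f_{\chi_s})$ has a pole of order at most $n$ at each point \eqref{eq:eta}. The operator $\partial_\beta$ multiplies $f_{\chi_s}$ by $s$, so (ii) follows.

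By (ii) for $-\beta$, the functional $\BT_{-\beta}\circ\cF_{Y_\beta}$ is killed by $p_\beta(-\partial_\beta)$. Choose a polynomial $u$ with $u\equiv1$ modulo $p_\beta(z)$ and $u\equiv0$ modulo $p_\beta(-z)$. Then (i) gives
\[
\BT_\beta=(\Theta^\circ\circ\cF_{Y_\beta}-\Theta^\circ)\circ u(\partial_\beta).
\]
The right side is continuous on the whole Schwartz space by Lemma \ref{lem:growth}. We use it to extend $\BT_\beta$, and (i)--(iii) follow by density.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Flat functions}

Let $f\in\cS(X_P(\A_E))$ and $\beta\in\Psi$. We say that $f$ is \textbf{flat along $\beta$} if
\[
\BT_\beta\big((\tau(t)\cF_{P|P'}f)^{Q'}_\gamma\big)=0
\]
for all $t\in\fa$, all $\gamma\in G(E)$, and all $P'\in\cP(M)$ for which $\beta$ is simple. Here $Q'\supset P'$ is the parabolic subgroup with $\Psi^{Q'}=\{\pm\beta\}$.

Flatness is preserved by Fourier transforms, by $\tau(t)$ and by all $\partial_{\beta'}$. By Proposition \ref{prop:rankone}(ii), $p_\beta(\partial_\beta)f$ is flat along $\beta$. For $S\subseteq\Psi$ put
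\[
\Box_S:=\prod_{\beta\in S}p_\beta(\partial_\beta),\qquad p_S(\lambda):=\prod_{\beta\in S}p_\beta(\la\lambda,\beta\ra),\qquad\Box:=\Box_\Psi .
\]
For $Q\supseteq P$ and $x\in X_Q^\circ(E)$, let $\Theta^\circ_x(h)$ be the sum of $h$ over the rational points of the fiber of $X_P^\circ\to X_Q^\circ$ above $x$.

\begin{lem}\label{lem:flat}
Suppose $h$ is flat along every $\beta\in\Psi^Q$.
\begin{enumerate}
\item We have $\Theta^\circ_x(h)=\Theta^\circ_x(\cF_{P|P'}h)$ for all $P'\subseteq Q$ and $x\in X_Q^\circ(E)$.
\item There is an open convex set $\mathcal C_Q\subseteq\fa^*$ such that for $\xi\in\mathcal C_Q$
\[
\sum_{x\in X_Q^\circ(E)}|\Theta_x^\circ(\tau(t)h)|\le C_{h,\xi}\,e^{-\la\xi,t\ra}\qquad\text{for all }t\in\fa,
\]
with a constant continuous in $h$. If $R\subseteq Q$, then $\mathcal C_Q$ contains all large multiples of any point of $C_R$. Also $\mathcal C_G=\fa^*$.
\end{enumerate}
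\end{lem}

\begin{proof}
For adjacent $P,P'$, sum Proposition \ref{prop:rankone}(i) over the rank one fibers above $x$. The boundary terms vanish by flatness. A gallery inside $Q$ then gives (i).

By (i) and Lemma \ref{lem:growth}, the bound in (ii) holds on
\[
\{\xi:\la\xi,\beta\ra>c\text{ for all }\beta\in\Psi_{P'}\}
\]
for each $P'\subseteq Q$. Taking geometric means, it holds on the convex hull $\mathcal C_Q$ of these sets.

Let $R\subseteq Q$ and $\xi\in C_R$. Choose $\zeta$ with $|\la\zeta,\beta\ra|>c$ for all $\beta\in\Psi^R$. For large $N$, each of the points $N\xi\pm\zeta$ lies in one of the sets above, for some $P'\subseteq R$. So $N\xi\in\mathcal C_Q$. When $Q=G$, the convex set $\mathcal C_G$ contains $0$ and the large multiples of every point, so it is all of $\fa^*$.
\end{proof}

Let $h$ be flat along all of $\Psi$. By the lemma, the function $t\mapsto\Theta^\circ(\tau(t)h)$ and its derivatives decay faster than any exponential. So its Laplace transform
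\[
\widehat h(\lambda):=\int_\fa\Theta^\circ(\tau(t)h)e^{\la\lambda,t\ra}dt
\]
is entire and decays rapidly on vertical tubes. It does not change when $h$ is replaced by $\cF_{P|P'}h$, and $\partial_\beta$ multiplies it by $\la\lambda,\beta\ra$.

For arbitrary $f$ define
\[
Z(f,\lambda):=\widehat{\Box f}(\lambda)/p_\Psi(\lambda).
\]
Then
\begin{equation}\label{eq:FE}
Z(\cF_{P|P'}f,\lambda)=Z(f,\lambda).
\end{equation}
If $f$ is flat along every $\beta\notin S$, then $\Box_Sf$ is flat along all of $\Psi$, and hence
\begin{equation}\label{eq:fewer}
Z(f,\lambda)=\widehat{\Box_Sf}(\lambda)/p_S(\lambda).
\end{equation}

\subsection{The functionals}

For each $R\supseteq M$ choose $\xi_R\in C_R$ such that, for $\beta\notin\Psi^R$, the number $|\la\xi_R,\beta\ra|$ exceeds the absolute values of the roots of $p_\beta$. With the measure $d\lambda$ dual to $dt$, put
\[
\cK_R(t):=\int_{\xi_R+i\fa^*}\frac{e^{\la\lambda,t\ra}}{p_\Psi(\lambda)}\,d\lambda,
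\]
and
\[
\varepsilon_R(f):=\int_{\xi_R+i\fa^*}Z(f,\lambda)\,d\lambda=\int_\fa\cK_R(t)\,\Theta^\circ(\tau(t)\Box f)\,dt .
\]
The first integral converges because $\Psi$ contains $\pm\beta_i$ for a basis $(\beta_i)$. The allowed points $\xi_R$ form a convex set over which $p_\Psi$ has no zeros, so the choice does not matter. Each $\varepsilon_R$ is continuous and $G(E)$-invariant. When $M=G$, the space $X_P$ is a point and $\varepsilon_G$ is evaluation at that point.

Define
\begin{equation}\label{eq:Theta}
\Theta(f):=\sum_{R\supseteq M}(-1)^{r(R)}\varepsilon_R(f),\qquad \ev_0(f):=\sum_{\la P,R\ra=G}(-1)^{r(R)}\varepsilon_R(f).
\end{equation}
The second formula is \eqref{eq:ev0}. By \eqref{eq:FE} we have $\Theta(\cF_{P|P'}f)=\Theta(f)$.

For $x\in X_Q^\circ(E)$, choose $\gamma\in G(E)$ above $x$ and set
\[
\ev_x(f):=\ev_0^{G_Q}(f_\gamma^Q),
\]
where the superscript refers to the same construction for $G_Q$. This does not depend on $\gamma$, because $\ev_0^{G_Q}$ is $G_Q(E)$-invariant. For $Q=P$ it gives $\ev_x(f)=f(x)$, which is Theorem \ref{thm:main}(i).

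\begin{lem}\label{lem:descent}
If $Q$ contains $P$ and $R$, then
\[
\varepsilon_R(f)=\sum_{\gamma\in Q^{\der}(E)\backslash G(E)}\varepsilon^{G_Q}_{R\cap G_Q}(f_\gamma^Q),
\]
and the sum converges absolutely.
\end{lem}

\begin{proof}
Let $S=\Psi^Q$ and $h=\Box_Sf$, and put $\theta(t)=\Theta^\circ(\tau(t)h)$. We may assume $\xi_R\in\mathcal C_Q$. By Lemma \ref{lem:flat}(ii), applied to $h$ and its derivatives, the Laplace transform of $\theta$ converges and decays rapidly on the tube over $\mathcal C_Q$. Applying $\Box_{\Psi-S}$ shows that it equals $p_S(\lambda)Z(f,\lambda)$.

The polynomial $p_S$ depends only on the restriction of $\lambda$ to $\fa^Q$. In the definition of $\varepsilon_R(f)$, integrate first over the annihilator of $\fa^Q$. Fourier inversion gives
\[
\varepsilon_R(f)=\int_{\fa^Q}\cK^{G_Q}_{R\cap G_Q}(t)\,\theta(t)\,dt
=\int_{\fa^Q}\cK^{G_Q}_{R\cap G_Q}(t)\sum_{x\in X_Q^\circ(E)}\Theta_x^\circ(\tau(t)h)\,dt .
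\]
The kernel is $O(e^{\la\xi_R,t\ra})$, and Lemma \ref{lem:flat}(ii) holds for all $\xi$ near $\xi_R$. So the sum and the integral converge absolutely and may be interchanged. The term of $x$ is then $\varepsilon^{G_Q}_{R\cap G_Q}(f_\gamma^Q)$.
\end{proof}

The map $R\mapsto R\cap G_Q$ is a bijection from the $R$ with $M\subseteq R\subseteq Q$ to the parabolic subgroups of $G_Q$ containing $M\cap G_Q$. It preserves $r(R)$. Moreover $\la P,R\ra=Q$ if and only if $P\cap G_Q$ and $R\cap G_Q$ generate $G_Q$. So Lemma \ref{lem:descent} gives
\[
\sum_{x\in X_Q^\circ(E)}\ev_x(f)=\sum_{\la P,R\ra=Q}(-1)^{r(R)}\varepsilon_R(f).
\]
Summing over $Q\supseteq P$ we obtain $\sum_{x\in X_P(E)}\ev_x(f)=\Theta(f)$. This proves Theorem \ref{thm:main}(iii).

\subsection{Locality}

\begin{lem}\label{lem:Euler}
Let $P\subseteq Q\neq G$. If $f$ is flat along every $\beta\in\Psi_P-\Psi^Q$, then $\ev_0(f)=0$.
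\end{lem}

\begin{proof}
Let $S=\Psi^Q\cup(-\Psi_P)$, the complement of $\Psi_P-\Psi^Q$ in $\Psi$. Call two points $\xi$ of $\fa^*$ equivalent if they give the same set $\{\beta\in S:\la\xi,\beta\ra<0\}$. Each equivalence class $C$ is a union of faces.

Suppose $C_R$ and $C_{R'}$ lie in the same class, and let $\beta\in S$. On the segment from $\xi_R$ to $\xi_{R'}$, the function $\la\cdot,\beta\ra$ is either everywhere nonnegative or everywhere smaller than all roots of $p_\beta$. By \eqref{eq:fewer} we can move one contour to the other, so $\varepsilon_R(f)=\varepsilon_{R'}(f)$.

By \eqref{eq:contain}, the group $\la P,R\ra$ is determined by the set of $\beta\in\Psi_P$ that are positive on $C_R$. Since $-\Psi_P\subseteq S$, it depends only on the class of $C_R$. It therefore suffices to show that
\[
\sum_{C_R\subseteq C}(-1)^{\dim C_R}=0
\]
for each class $C$ on which $\la P,R\ra=G$. This sum is the compactly supported Euler characteristic $\chi_c(C)$.

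Choose $\zeta\in C_Q$. It vanishes on $\Psi^Q$ and is positive on $\Psi_P-\Psi^Q$. The class $C$ is cut out by conditions that involve only $\Psi^Q$, and by one inequality $\la\xi,\beta\ra>0$ or $\la\xi,\beta\ra\le0$ for each $\beta\in\Psi_P-\Psi^Q$. Since $R\not\subseteq Q$, at least one inequality of the second kind occurs, by \eqref{eq:contain}.

Hence every line parallel to $\zeta$ meets $C$ either in the empty set or in an interval $(u_0,u_1]$ with $-\infty\le u_0<u_1<\infty$. All of these have $\chi_c=0$. Fubini's theorem for the Euler characteristic of semialgebraic sets gives $\chi_c(C)=0$.
\end{proof}

We now prove Theorem \ref{thm:main}(ii). The restriction of $\phi$ to the fiber over $x$ is a locally constant function on $Y_Q(E_v)$ with value $\phi(x)$ at the origin. So we may assume $x=0$, and then that $\phi(0)=0$. By Lemma \ref{lem:module}, it is enough to show that $\ev_0(f)=0$ when $f=f_v\otimes f^v$ and
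\[
f_v=\cF_{P''|P}h,\qquad h\in C_c^\infty(X_{P''}^\circ(E_v)),\qquad P,P''\subseteq Q\ne G .
\]
Let $\beta\in\Psi_P-\Psi^Q$, so that also $\beta\in\Psi_{P''}$. Suppose $\beta$ is simple for $P'$. By \eqref{eq:denominator},
\[
\cF_{P|P'}f_v=\prod_{\beta'\in\Psi_{P'}-\Psi_{P''}}d_{\beta'}^{-1}h'
\]
with $h'$ compactly supported, and $\beta$ is not among the $\beta'$. By \eqref{eq:support}, the restriction of this function to each fiber $Y_\beta^\circ(E_v)$ has compact support. So $f$ is flat along $\beta$ by Proposition \ref{prop:rankone}(iii). Now Lemma \ref{lem:Euler} gives $\ev_0(f)=0$.

It remains to prove uniqueness. Take any family satisfying (i)--(iii), let $\Theta'$ be its sum, and fix a finite place $v$. By (i) and (ii), $\Theta'=\Theta^\circ$ on functions on $X_{P'}$ whose component at $v$ lies in $C_c^\infty(X_{P'}^\circ(E_v))$. The Fourier transforms of these functions span $\cS(X_P(\A_E))$, so (iii) gives $\Theta'=\Theta$. Finally, by (ii) and dominated convergence, the functional at $x$ is the limit of $\Theta(\one_Uf)$ as $U$ shrinks through the compact open neighborhoods of $x$ in $X_P(E_v)$. This completes the proof of Theorem \ref{thm:main}.\qed

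\begin{rem}
For $G=\mathrm{SL}_2$ we have $p_\Psi(\lambda)=1-\lambda^2$. Formula \eqref{eq:ev0} reads
\[
\ev_0(f)=-\frac12\int_\RR e^{-t}\,\Theta^\circ(\tau(t)\Box f)\,dt,
\]
and this equals $f(0)$. For the Borel subgroup of $\mathrm{SL}_3$, the sum defining $\Theta$ has thirteen terms. One comes from the open orbit, two from each of the two orbits $\A^3-\{0\}$, and eight from the origin.
\end{rem}

\section{Proof of Theorem \ref{thm:linear}}\label{sec:linear}

In this section $M$ is of linear type, so each $\BT_\beta$ is evaluation at the origin of the vector space $Y_\beta$.

\begin{proof}[Proof of \textup{(i)}]
As before we may assume $x=0$ and $\phi(0)=0$. By Hadamard's lemma, $\phi$ is a sum of products of a tempered function with a real linear form $\ell$ on some $V_i(E_v)$. By Proposition \ref{prop:arch}(ii), it suffices to show that $\ev_0(\ell f)=0$.

Let $Q\supseteq P$ be the parabolic subgroup with $I_Q=\{i\}$. Let $\beta\in\Psi_P-\Psi^Q$, so that $\la\omega_i,\beta\ra>0$, and suppose $\beta$ is simple for $P'$. By Proposition \ref{prop:arch}(iv),
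\[
\cF_{P|P'}(\ell f)=D\,\cF_{P|P'}f
\]
for some $D\in\cD(X_{P'}^\circ)$ acting at $v$. Fourier transforms commute with $\tau$. So $D$, like $\ell$, is homogeneous of degree $\la\omega_i,\beta\ra$ for the positive real dilations along $\beta$.

In a local trivialization with fiber $Y_\beta$, we can therefore write $D$ as a sum of terms $y^\mu\partial_y^\nu\otimes D_{\mu\nu}$ with $|\mu|>|\nu|$. Here $y$ denotes real linear coordinates on $Y_\beta(E_v)$, and $D_{\mu\nu}$ acts on the base. By Proposition \ref{prop:arch}(iii), $\cF_{P|P'}f$ is smooth across $y=0$. So $D\,\cF_{P|P'}f$ vanishes at $y=0$, and $\ell f$ is flat along $\beta$. Lemma \ref{lem:Euler} finishes the proof.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let $\ell\in V_{P'}^\vee(E)$ and $x\in X_{P'}(E)$. By (i) and Theorem \ref{thm:main}(ii),
\[
\ev_x(\psi(\ell)f)=\psi(\ell(x))\,\ev_x(f)=\ev_x(f).
\]
Since $\Theta$ is also invariant under $G(E)$ and under Fourier transforms, it is $\Gamma$-invariant.

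Conversely, let $\Lambda$ be continuous and $\Gamma$-invariant, and let $f$ be a pure tensor. The distribution $\phi\mapsto\Lambda(\phi f)$ on $V_P(\A_E)$ is unchanged by multiplication by the characters $\psi(\ell)$ with $\ell\in V_P^\vee(E)$. So it is a sum of point masses at rational points:
\[
\Lambda(\phi f)=\sum_{y\in X_P(E)}\phi(y)\Lambda_y(f),\qquad\text{with}\qquad \Lambda_y(\phi f)=\phi(y)\Lambda_y(f).
\]
Let $y\in X_P^\circ(E)$. Near $y$, each local component of $f$ is the restriction of a smooth function on $V_P(E_v)$. So $\Lambda_y$ kills every pure tensor that vanishes at $y$, and hence $\Lambda_y(f)=c_yf(y)$. By $G(E)$-invariance, $c_y=c_P$ does not depend on $y$.

Fix a finite place $v$. If $f_v\in C_c^\infty(X_P^\circ(E_v))$, then $\Lambda_y(f)=0$ for $y\notin X_P^\circ(E)$. Letting $\phi$ tend to $1$ as in Proposition \ref{prop:arch}(ii), we find that $\Lambda(f)=c_P\Theta^\circ(f)=c_P\Theta(f)$ for such $f$. The same argument applies to each $P'$. Thus $\Lambda=c_{P'}\Theta$ on the space $\mathcal W_{P'}$ of functions $f$ such that $\cF_{P|P'}f$ has compact support in $X_{P'}^\circ(E_v)$ at $v$. These spaces span $\cS(X_P(\A_E))$.

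It remains to see that the constants $c_{P'}$ are equal. Take $f_v=\prod_{\beta\in\Psi}d_\beta\cdot h$ with $0\ne h\in C_c^\infty(X_P^\circ(E_v))$. Then $f_v\neq0$, and $f_v\otimes f^v$ lies in every $\mathcal W_{P'}$ by \eqref{eq:denominator}. Choose a rational point $y$ with $f_v(y)\ne0$. Choose $f^v$ with $f^v(y)\neq0$ and with small support at infinity. Then $\Theta(f_v\otimes f^v)=f_v(y)f^v(y)\ne0$. So all the $c_{P'}$ agree, and $\Lambda$ is a multiple of $\Theta$.
\end{proof}

\end{document}
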